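\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cond}[thm]{Condition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\A{\mathbb{A}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\X{\mathbb{X}}
\def\1{\mathbf{1}}
\def\bd{\mathbf{d}}
\def\d{\mathrm{d}}
\def\ve{\varepsilon}
\def\GL{\mathrm{GL}}
\def\PGL{\mathrm{PGL}}
\def\Ad{\mathrm{Ad}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cU{\mathcal{U}}
\def\cX{\mathcal{X}}
\def\cZ{\mathcal{Z}}
\def\fa{\mathfrak{a}}
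\def\fb{\mathfrak{b}}
\def\fc{\mathfrak{c}}
\def\ff{\mathfrak{f}}
\def\fl{\mathfrak{l}}
\def\fm{\mathfrak{m}}
\def\fn{\mathfrak{n}}
\def\fo{\mathfrak{o}}
\def\fp{\mathfrak{p}}

\title[Quantitative nonvanishing of toric periods]{Moments of central values and quantitative nonvanishing of toric periods on $\GL_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be an infinite-dimensional cuspidal representation, with trivial central character, of the unit group of a quaternion algebra over an arbitrary number field, and suppose $L(1/2,\pi)\neq0$.
We prove that $\pi$ has a nonzero toric period for $\gg X/(\log X)^{3-2\sqrt2+\epsilon}$ quadratic extensions of conductor at most $X$, under any local conditions that do not force the period to vanish.
Here $3-2\sqrt2=0.1715\ldots$.
This follows from upper and lower bounds of the same order for the $k$-th moment of the twisted central values, for every real $k$ with $2-\sqrt2<k\le2$.
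The results are unconditional and include Maass forms.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{sec:intro}

Let $D$ be a quaternion algebra over a number field $F$ with adele ring $\A$.
Let $\pi$ be an irreducible infinite-dimensional cuspidal automorphic representation of $D_\A^\times$ on which the center acts trivially.
Suzuki and Wakatsuki \cite[Theorem 1.7]{SW1} proved that if $L(\frac12,\pi)\neq0$, then $\pi$ has a nonzero toric period for infinitely many quadratic extensions satisfying suitably chosen local conditions.
The aim of this paper is to count these extensions.
There are $\asymp X$ extensions of conductor at most $X$ with given local conditions.
We show that for large $X$ at least $X/(\log X)^{0.172}$ of them give a nonzero period, unless there is a local obstruction.
Nothing is assumed about $F$, $D$, or the archimedean components of $\pi$.

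\subsection{Toric periods and root numbers}

For a quadratic extension $E\subset D$ of $F$, the representation $\pi$ is called $E^\times$-distinguished when the toric period
\[
\mathcal P_E(\phi)\coloneqq\int_{\A^\times E^\times\backslash\A_E^\times}\phi(h)\,\d h
\]
is nonzero for some $\phi\in\pi$.
For a place $v$ and a quadratic \'etale algebra $\cE_v\subset D_v$, the component $\pi_v$ is called $\cE_v^\times$-distinguished when it carries a nonzero $\cE_v^\times$-invariant linear form.
Write $\eta_E$ and $\eta_{\cE_v}$ for the associated quadratic characters.
All $L$-functions and $\ve$-factors of $\pi$ are those of its Jacquet--Langlands transfer $\pi'$ to $\PGL_2(\A)$.
We use two known criteria.
\begin{itemize}
\item (Waldspurger \cite{Wa}) $\pi$ is $E^\times$-distinguished if and only if every $\pi_v$ is $E_v^\times$-distinguished and $L(\frac12,\pi)L(\frac12,\pi\otimes\eta_E)\neq0$.
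\item (Tunnell \cite{Tu}, Saito \cite{Sa}) $\pi_v$ is $\cE_v^\times$-distinguished if and only if
\begin{equation}\label{eq:TS}
\ve(\tfrac12,\pi_v)\,\ve(\tfrac12,\pi_v\otimes\eta_{\cE_v})\,\eta_{\cE_v}(-1)=\ve(D_v),
\end{equation}
where $\ve(D_v)$ is $1$ if $D_v$ is split and $-1$ otherwise.
\end{itemize}

Fix a finite set $S$ of places containing the archimedean places and those where $\pi'$ ramifies.
Then $D$ is split outside $S$.
Given a tuple $\cE_S=(\cE_v)_{v\in S}$ of quadratic \'etale algebras, let $\cX(\cE_S;X)$ be the set of isomorphism classes of quadratic extensions $E/F$ such that
\[
E_v\cong\cE_v\quad(v\in S),\qquad N(\ff_E^S)\le X.
\]
Here $\ff_E^S$ is the part of the conductor of $\eta_E$ outside $S$.
For $v\notin S$ we have $\ve(\frac12,\pi_v\otimes\eta_{E_v})=\eta_{E_v}(-1)$.
Hence all the twists $\pi'\otimes\eta_E$ in this family have the root number
\[
\ve(\cE_S)\coloneqq\prod_{v\in S}\ve(\tfrac12,\pi_v\otimes\eta_{\cE_v})\,\eta_{\cE_v}(-1).
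\]
We call $\cE_S$ \emph{admissible} if, for each $v\in S$, the algebra $\cE_v$ embeds in $D_v$ and $\pi_v$ is $\cE_v^\times$-distinguished.

\subsection{Moments}

The values $L(\frac12,\pi\otimes\eta_E)$ are nonnegative by a theorem of Guo \cite{Guo}.
Set $\beta(k)\coloneqq k(k-1)/2$.
The next theorem gives the order of magnitude predicted by Keating and Snaith \cite{KS}.
It does not require $L(\frac12,\pi)\ne0$.

\begin{thm}\label{thm:moments}
Suppose $\ve(\cE_S)=1$. For each real $k$ with $2-\sqrt2<k\le2$ and all sufficiently large $X$, we have
\[
\sum_{E\in\cX(\cE_S;X)}L(\tfrac12,\pi\otimes\eta_E)^k\asymp X(\log X)^{\beta(k)}.
\]
The upper bound holds for all $0<k\le2$.
The implied constants depend on $F$, $\pi$, $S$ and $k$.
\end{thm}

The proof is completed in \S\ref{sec:proof}.
The theorem determines the frequency of large central values.

\begin{cor}\label{cor:large}
Suppose $\ve(\cE_S)=1$ and $\frac32-\sqrt2<\alpha<\frac32$. Then
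\[
\#\{E\in\cX(\cE_S;X)\mid L(\tfrac12,\pi\otimes\eta_E)\ge(\log X)^\alpha\}
=X(\log X)^{-\frac12(\alpha+\frac12)^2+o(1)}.
\]
\end{cor}
\begin{proof}
The upper bound is Markov's inequality for the moment of order $\alpha+\frac12$.
For the lower bound, take a small $\delta>0$ and set $k=\alpha+\frac12+\delta$.
We have
\[
\beta(k-\delta)+\delta\alpha=\beta(k+\delta)-\delta(\alpha+2\delta)=\beta(k)-\delta^2/2.
\]
Thus, by the upper bounds for the moments of order $k\pm\delta$, the values outside the interval $[(\log X)^\alpha,(\log X)^{\alpha+2\delta}]$ contribute $o(X(\log X)^{\beta(k)})$ to the $k$-th moment.
Therefore $\gg X(\log X)^{\beta(k)-k(\alpha+2\delta)}$ values lie in this interval.
Now let $\delta$ tend to $0$.
\end{proof}

\subsection{Nonvanishing theorem}

The following is our main result.

\begin{thm}\label{thm:main}
Suppose that $L(\frac12,\pi)\neq0$ and that $\cE_S$ is admissible.
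For every $\epsilon>0$ and all sufficiently large $X$, we have
\[
\#\{E\in\cX(\cE_S;X)\mid \text{$\pi$ is $E^\times$-distinguished}\}\ge\frac{X}{(\log X)^{3-2\sqrt2+\epsilon}}.
\]
\end{thm}
\begin{proof}
Multiplying \eqref{eq:TS} over $v\in S$ gives $\ve(\frac12,\pi)\,\ve(\cE_S)=\prod_v\ve(D_v)=1$.
Since $L(\frac12,\pi)\ne0$, we obtain $\ve(\cE_S)=1$.
Every $E\in\cX(\cE_S;X)$ embeds in $D$, because it does so at each place.
Moreover \eqref{eq:TS} holds automatically for $E_v$ when $v\notin S$.
Hence $\pi$ is $E^\times$-distinguished exactly when $L(\frac12,\pi\otimes\eta_E)\neq0$.
Apply Corollary \ref{cor:large} with $\alpha$ close to $\frac32-\sqrt2$, and note that $\frac12(2-\sqrt2)^2=3-2\sqrt2$.
\end{proof}

Both hypotheses are necessary for the set in Theorem \ref{thm:main} to be nonempty.
When $L(\frac12,\pi)\ne0$, admissible tuples exist by \cite[Theorem 1.7]{SW1}.

\begin{rem}\label{rem:limit}
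In analogy with Goldfeld's conjecture, one expects almost all $E$ in the family to give a nonzero period.
We prove neither this nor a positive proportion.
The method stops for the following reason.
The twists which dominate the $k$-th moment contribute about $X(\log X)^{2k-1-k^2/2}$ to the second moment.
We cannot mollify the last piece of the approximate functional equation, and its second moment is bounded only by $X(\log X)^{o(1)}$.
The former quantity exceeds the latter when $2-\sqrt2<k\le 2$, but not for smaller $k$.
\end{rem}

\subsection{Prior studies}

Over a general number field, Friedberg and Hoffstein \cite[Theorem B]{FH} found infinitely many nonvanishing twists in every family with root number $1$.
Suzuki and Wakatsuki \cite{SW2} evaluated the first moment of the central values for admissible $\cE_S$ when $L(\frac12,\pi)\neq0$.
Comparing the first moment with the second cannot give more than $\gg X/\log X$ nonvanishing twists.
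We know of no better bound in the literature for general $\pi$, even for a Maass form on $\mathrm{SL}_2(\Z)$.

More is known for holomorphic forms over $\Q$, where congruences are available.
Ono and Skinner \cite{OS} obtained $\gg X/\log X$ nonvanishing twists.
Ono \cite{On} obtained $\gg X/(\log X)^{1-a}$ for some $a>0$ under a condition modulo $2$.
For elliptic curves without rational $2$-torsion, Kriz and Nordentoft \cite{KN} have $a=\frac13$ or $\frac23$, whereas Corollary \ref{cor:large} gives $a=0.828$ for every $\pi$.
For elliptic curves over $\Q$, however, there are results stronger than ours.
Kriz and Li \cite{KL} obtained a positive proportion for curves with a rational $3$-isogeny.
The recent preprint \cite{OA1}, building on Smith \cite{Sm}, gives a proof of Goldfeld's density conjecture for all elliptic curves over $\Q$.
These arguments depend on algebraic structure which a general $\pi$ is not known to have.

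Several cases of Theorem \ref{thm:moments} are known over $\Q$.
Radziwi\l\l\ and Soundararajan \cite{RS} proved the upper bound for $k\le1$ for elliptic curves.
For holomorphic forms of level one, Gao and Zhao \cite{GZ} proved the lower bound for $k\ge1$, and X. Li \cite{Li} proved an asymptotic formula for $k=2$.
We have not found in the literature an unconditional lower bound of the right order for any $0<k<1$.

Our proof uses the following ideas from earlier work.
\begin{itemize}
\item Theorem \ref{thm:meansquare} is a version of the key estimate of \cite{Li}, and we use Li's device of enlarging the family by squares of primes.
The dual Euler product goes back to \cite{SY}, and the use of reciprocity follows the theory of double Dirichlet series, as in \cite{FF}.
We give a complete proof, since we need the estimate over $F$ and without the Ramanujan conjecture.
\item We cut the approximate functional equation into pieces, give shorter mollifiers to the longer pieces, and leave the last piece unmollified.
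This scheme, together with the comparison with a random model, appears in \cite{OA2}, where it is applied to derivatives of high order for elliptic curves over $\Q$.
\item Truncated exponentials of prime sums are used as in \cite{Ha} and \cite{RS}, and H\"older's inequality as in \cite{HS}.
Barriers for partial sums over primes are familiar from large deviation estimates such as \cite{AB}.
\end{itemize}
For the central value itself, the pieces cannot be compared on a typical twist, because the partial Euler products tend to decrease.
The main point of this paper is to compare them on the rarer twists for which these products increase steadily.

\subsection{Organization of this paper}

In \S\ref{sec:prelim} we collect facts on quadratic characters and Euler products.
In \S\ref{sec:twisted} we prove a mean square bound with no logarithmic loss and deduce a formula for twisted moments.
In \S\ref{sec:mollified} we decompose the central value and estimate mollified moments of the pieces.
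Theorem \ref{thm:moments} is proved in \S\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

From now on we write $\pi$ for $\pi'$.
If $S$ is enlarged, a family splits into finitely many families with the same root number.
On each of them, the old and new values of $N(\ff_E^S)$ have a constant ratio.
Hence we may assume the following in proving Theorem \ref{thm:moments}.

\begin{cond}\label{cond:S}
The ring $\fo_S$ of $S$-integers is a principal ideal domain.
The set $S$ contains the dyadic places and all primes of norm less than a large absolute constant.
\end{cond}

An ideal means a nonzero integral ideal of $\fo_S$, and $|\fn|$ denotes the norm of $\fn$.
The letter $\fp$ denotes a prime ideal, $q=|\fp|$, and $\omega(\fn)$ is the number of primes dividing $\fn$.
The letter $C$ denotes positive constants depending only on $F$, $\pi$ and $S$, not necessarily the same at each occurrence.
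Implied constants may also depend on fixed test functions, on $k$, and on the integer $A$ of \S\ref{sec:twisted}.

\subsection{Quadratic characters}

Set $G\coloneqq F^\times/F^{\times2}$ and $G_S\coloneqq\prod_{v\in S}F_v^\times/F_v^{\times2}$.
Let $(\ ,\ )_S$ be the product of the Hilbert symbols at the places of $S$, a nondegenerate pairing on $G_S$.
For $d\in G$, let $d_S$ be its image in $G_S$ and $\chi_d$ the associated Hecke character.
Let $\ff(d)$ be the product of the primes $\fp$ at which $d$ has odd valuation, and put $|d|\coloneqq|\ff(d)|$.
We view $\chi_d$ as a completely multiplicative function on ideals which vanishes at the primes dividing $\ff(d)$.
Up to the split algebra, the families of \S\ref{sec:intro} are the sets
\[
\cF_\sigma\coloneqq\{d\in G\mid d_S=\sigma\},\qquad\sigma\in G_S.
\]
By Condition \ref{cond:S}, the map $\ff$ takes every squarefree ideal as a value.
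Its fibers are the cosets of $\cU\coloneqq\fo_S^\times/\fo_S^{\times2}$, which has order $2^{|S|}$.
In particular $\#\{d\in G\mid|d|\le Y\}\ll Y$.

\begin{lem}\label{lem:recip}
For squarefree ideals $\fc$ and $\fm$, we have
\[
\sum_{d\in\cF_\sigma,\ \ff(d)=\fc}\chi_d(\fm)=2^{-|S|}\sum_{n\in G,\ \ff(n)=\fm}(\sigma,n)_S\,\chi_n(\fc).
\]
\end{lem}
\begin{proof}
An element of $\cU$ with trivial image in $G_S$ defines an unramified extension split at $S$, so it is trivial by Condition \ref{cond:S}.
Thus $\cU\subset G_S$.
This subgroup is isotropic by the product formula.
Since $|G_S|=\prod_{v\in S}4/|2|_v=4^{|S|}$, it is its own orthogonal complement.

Both sides of the identity vanish unless $\fc$ and $\fm$ are coprime.
In that case, choose $d_0$ with $\ff(d_0)=\fc$.
The product formula gives $\chi_n(\fc)=(d_0,n)_S\chi_{d_0}(\fm)$.
Hence the right side equals $\chi_{d_0}(\fm)$ if $\sigma\in d_{0,S}\,\cU$, and $0$ otherwise.
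In the former case we may take $d_0\in\cF_\sigma$, and $d_0$ gives the only term on the left.
In the latter case the left sum is empty.
\end{proof}

We also need imprimitive characters.
Let $\widetilde\cF_\sigma$ be the set of pairs $\bd=(d,\fb)$ with $d\in\cF_\sigma$ and $\fb$ an ideal.
Put $|\bd|\coloneqq|d||\fb|^2$.
Let $\chi_\bd(\fm)$ be $\chi_d(\fm)$ if $\fm$ is prime to $\fb$, and $0$ otherwise.
We identify $d$ with $(d,\fo_S)$.
Set
\[
\cD(w,\fm)\coloneqq\sum_{\bd\in\widetilde\cF_\sigma}\chi_\bd(\fm)|\bd|^{-w},\qquad
\kappa_S\coloneqq2^{-|S|}\operatorname*{Res}_{w=1}\zeta_F^S(w).
\]

\begin{lem}\label{lem:dual}
The series $\cD(w,\fm)$ continues meromorphically to $\C$, with polynomial growth in vertical strips.
It is entire unless $\fm$ is a square.
In that case its only pole is a simple one at $w=1$, with residue $\kappa_S\prod_{\fp\mid\fm}(1-q^{-1})$.
For $\Re w<0$ we have
\begin{equation}\label{eq:dual}
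\cD(w,\fm)=|\fm|^{\frac12-w}\sum_{d\in G}\Gamma_{d_S}(w)\,|d|^{w-1}g_d(\fm,w).
\end{equation}
The functions $\Gamma_{\sigma'}(w)$, $\sigma'\in G_S$, are independent of $\fm$, holomorphic for $\Re w<\frac12$, and of polynomial growth in vertical strips there.
The function $g_d$ is multiplicative in $\fm$, and for $m\ge1$
\[
g_d(\fp^m,w)=
\begin{cases}
q^{(m-1)(w-\frac12)}(1-q^{2w-2})\chi_d(\fp)&\text{if $m$ is odd},\\
q^{m(w-\frac12)}(1-q^{-1})&\text{if $m$ is even and $\fp\nmid\ff(d)$},\\
q^{m(w-\frac12)}(1-q^{1-2w})&\text{if $m$ is even and $\fp\mid\ff(d)$}.
\end{cases}
\]
\end{lem}
\begin{proof}
Let $\fm_0$ be the product of the primes dividing $\fm$ to an odd power.
Lemma \ref{lem:recip} gives
\[
\cD(w,\fm)=2^{-|S|}\sum_{\ff(n)=\fm_0}(\sigma,n)_S\,L^S(w,\chi_n)\prod_{\fp\mid\fm}(1-\chi_n(\fp)q^{-w}).
\]
This proves the assertions on the continuation and the pole.
Quadratic Hecke characters have root number $1$, so
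\[
L^S(w,\chi_n)=\Gamma(w,n_S)\,|\fm_0|^{\frac12-w}L^S(1-w,\chi_n),
\]
where $\Gamma(w,n_S)$ depends only on $n_S$, is holomorphic for $\Re w<1$, and has polynomial growth.
Define $\Gamma_{\sigma'}$ by the Fourier expansion on $G_S$
\[
\zeta_F^S(2-2w)\,(\sigma,n)_S\,\Gamma(w,n_S)=\sum_{\sigma'\in G_S}\Gamma_{\sigma'}(w)\,(\sigma',n)_S.
\]
The Euler factor at $\fp$ of $\zeta_F^S(2-2w)^{-1}L^S(1-w,\chi_n)\prod_{\fp\mid\fm}(1-\chi_n(\fp)q^{-w})$ is
\[
1+\chi_n(\fp)q^{w-1},\qquad 1-q^{2w-2},\qquad\text{or}\qquad 1-q^{-1}+\chi_n(\fp)q^{w-1}(1-q^{1-2w}),
\]
according as the exponent of $\fp$ in $\fm$ is zero, odd, or positive and even.
Multiplying out gives a linear combination of the $\chi_n(\fc)$ with $\fc$ squarefree, whose coefficients do not depend on $n$.
We sum over $n$ by Lemma \ref{lem:recip}, with $\sigma'$ in place of $\sigma$, and obtain \eqref{eq:dual}.
\end{proof}

For $\Re w\le\frac14$, these formulas give $|g_d(\fp^m,w)|\le2$ and
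\begin{equation}\label{eq:g}
g_d(\fp,w)=\chi_d(\fp)+O(q^{-\frac32}),\qquad g_d(\fp^2,w)=\chi_d(\fp)^2-1+O(q^{-\frac12}).
\end{equation}

\subsection{\texorpdfstring{$L$}{L}-functions}\label{sec:L}

Write $L^S(s,\pi)=\sum_\fn\lambda(\fn)|\fn|^{-s}$, where the coefficients are real, and set
\[
L(s,\bd)\coloneqq\sum_\fn\lambda(\fn)\chi_\bd(\fn)|\fn|^{-s}.
\]
Thus $L(s,d)=L^S(s,\pi\otimes\chi_d)$.
By Blomer and Brumley \cite{BB}, the Satake parameters at $\fp$ have absolute value at most $q^{7/64}$, and all local factors of $\pi\otimes\chi_d$ are holomorphic for $\Re s>\frac7{64}$.
These factors are positive at $s=\frac12$.
Hence, on $\cF_\sigma$, the value $L(\frac12,d)$ is a fixed positive multiple of $L(\frac12,\pi\otimes\chi_d)$, and it is nonnegative.

The function $L(s,d)$ is entire.
For $d\in\cF_\sigma$ its functional equation is
\begin{equation}\label{eq:FE}
\gamma(z)|d|^zL(\tfrac12+z,d)=\ve_\sigma\,\gamma(-z)|d|^{-z}L(\tfrac12-z,d),
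\end{equation}
where $\ve_\sigma=\pm1$ and $\gamma(z)=b_\sigma^z\prod_{v\in S}L(\frac12+z,\pi_v\otimes\chi_{d,v})$ depend only on $\sigma$, and $b_\sigma>0$.
In vertical strips contained in $\Re z\ge-\frac14$, the function $\gamma(z)$ is holomorphic and decays exponentially, and $\gamma(z)/\gamma(-z)$ is holomorphic with polynomial growth.
The convexity bound gives
\begin{equation}\label{eq:convex}
L(\tfrac12+it,d)\ll|d|\,(1+|t|)^C.
\end{equation}

The function $L^S(s,\pi,\Ad)$ is entire and of polynomial growth in vertical strips \cite{GJ}.
The product $L^S(s,\pi\times\pi)=\zeta_F^S(s)L^S(s,\pi,\Ad)$ has a simple pole at $s=1$ with positive residue.
Furthermore
\begin{equation}\label{eq:edge}
L^S(s,\pi\times\pi)^{-1}\ll(1+|s|)^C\qquad(1\le\Re s\le10).
\end{equation}
On the line $\Re s=1$ this is \cite[Theorem 5]{Br}.
It extends to $\Re s\le1+(2+|s|)^{-C}$ by the polynomial bound for the derivative.
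In the remaining range it follows from $|L^S(s,\pi\times\pi)|^{-1}\le L^S(\Re s,\pi\times\pi)$, which holds because the logarithm has nonnegative coefficients.

For $i\ge1$, we call the set of $\fp$ with $e^{i-1}<\log q\le e^i$ the $i$-th \emph{block}.
Let $v_i$ be the sum of $\lambda(\fp)^2/q$ over this block.

\begin{lem}\label{lem:mertens}
We have $v_i\ll1$ and $\sum_{i\le n}v_i=n+O(1)$.
\end{lem}
\begin{proof}
Take the logarithm and the logarithmic derivative of $L^S(s,\pi\times\pi)$ for $1<s\le2$.
Higher prime powers contribute $O(1)$ by \cite{BB}, so
\[
\sum_\fp\frac{\lambda(\fp)^2}{q^s}=\log\frac1{s-1}+O(1),\qquad
\sum_\fp\frac{\lambda(\fp)^2\log q}{q^s}\ll\frac1{s-1}.
\]
The second estimate at $s=1+e^{-i}$ gives $v_i\ll1$.
At $s=1+e^{-n}$, the first sum differs from $\sum_{i\le n}v_i$ by
$\ll\sum_{i\le n}e^{i-n}+\sum_{i>n}\exp(-e^{i-n-1})\ll1$.
\end{proof}

\subsection{Euler products}\label{sec:euler}

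Let $r\in\{0,1,2\}$ and $z=(z_1,\dots,z_r)$ with $\Re z_l>-\frac1{64}$.
Define $c_m=c_m(\fp,z)$ by
\[
L_\fp(z;\xi)\coloneqq\prod_{l=1}^r\big(1-\lambda(\fp)\xi q^{-\frac12-z_l}+\xi^2q^{-1-2z_l}\big)^{-1}=\sum_{m\ge0}c_m\xi^m.
\]
The bound for the Satake parameters gives
\begin{equation}\label{eq:cm}
|c_m|\le(m+1)^3q^{-3m/8}.
\end{equation}
Set $\cZ_0\coloneqq1$, $\cZ_1(z)\coloneqq L^S(1+2z_1,\pi,\Ad)$, and
\[
\cZ_2(z)\coloneqq L^S(1+2z_1,\pi,\Ad)\,L^S(1+2z_2,\pi,\Ad)\,L^S(1+z_1+z_2,\pi\times\pi).
\]
The Euler factor of $\cZ_r$ at $\fp$ is $1+c_2+O(q^{-3/2})$.
By \eqref{eq:edge}, the function $\cZ_r^{-1}$ is holomorphic near the region $0\le\Re z_l\le2$.
It and its derivatives have polynomial growth in that region.

Let $\X(\fp)$ be independent random variables, equal to $0$ with probability $1/(q+1)$ and to each of $\pm1$ with probability $q/(2q+2)$.
Extend $\X$ completely multiplicatively.
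Then $\E[\X(\fm)]$ is $\prod_{\fp\mid\fm}q/(q+1)$ if $\fm$ is a square, and $0$ otherwise.
For $\Re z_l>0$, set
\[
\cH(z)\coloneqq\prod_\fp\E[L_\fp(z;\X(\fp))].
\]
Each factor is $1+c_2+O(q^{-9/8})$, and is close to $1$ by Condition \ref{cond:S}.
Thus $\cH/\cZ_r$ extends to a bounded holomorphic function on $\Re z_l>-\frac1{64}$, which is positive at $z=0$.

For a function $Q$ of finitely many of the $\X(\fp)$, put
\[
\E_z[Q]\coloneqq\E\Big[Q\prod_\fp\varrho_\fp\Big],\qquad
\varrho_\fp\coloneqq\frac{L_\fp(z;\X(\fp))}{\E[L_\fp(z;\X(\fp))]},
\]
where the product is over any finite set containing the primes on which $Q$ depends.
The functional $\E_z$ is multiplicative on functions of disjoint sets of primes, and $|\E_z[\X(\fl)]|\le2^{\omega(\fl)}\le|\fl|$.
For $\Re z_l>0$, comparison of Euler factors gives
\begin{equation}\label{eq:model}
\sum_{\fn_1,\dots,\fn_r}\E[\X(\fl\fn_1\cdots\fn_r)]\prod_l\frac{\lambda(\fn_l)}{|\fn_l|^{\frac12+z_l}}=\cH(z)\,\E_z[\X(\fl)].
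\end{equation}
The series converges absolutely. Indeed, uniformly in $\fl$ and $0<\eta\le1$,
\begin{equation}\label{eq:abs}
\sum_{\fl\fn_1\cdots\fn_r=\square}\ \prod_l\frac{|\lambda(\fn_l)|}{|\fn_l|^{\frac12+\eta}}\ll\eta^{-C}.
\end{equation}
To see this, note that the Euler factor on the left is at most $1$ when $\fp$ divides $\fl$ to an odd power.
Otherwise it is $1+O((1+\lambda(\fp)^2)q^{-1-2\eta}+q^{-3/2})$.

\section{Twisted moments}\label{sec:twisted}

\subsection{Statements}

Let $A$ be a large integer, at least as large as the exponent in \eqref{eq:convex}.
It will be fixed in \S\ref{sec:proofms}.
The constants denoted by $C$ do not depend on $A$.
Write $|d|\sim Y$ for $Y\le|d|<2Y$.
For $u,t\in\R$ and $Y\ge1$, set
\begin{gather*}
\Theta_d(u,t)\coloneqq\int_\R L(\tfrac12+i\tau,d)\,e^{iu\tau-(\tau-t)^2}\d\tau,\\
M(Y)\coloneqq1+\sup_{u,t}\frac1{Y(2+|t|)^{2A}}\sum_{d\in G,\ |d|\sim Y}|\Theta_d(u,t)|^2.
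\end{gather*}

\begin{thm}\label{thm:meansquare}
If $A$ is sufficiently large, then $M(Y)\ll1$ for all $Y\ge1$.
\end{thm}

Let $r\in\{0,1,2\}$.
By a \emph{kernel} we mean a smooth function $\Phi(x;z)$ which is supported in $\frac12\le x\le16$ and holomorphic for $0<\Re z_l\le6$.
We require that it and its $x$-derivatives decrease rapidly on closed substrips.
Set $B\coloneqq A+C_0$, where $C_0$ is a sufficiently large integer independent of $A$, and
\[
\|\Phi\|_\eta\coloneqq\sup\Big\{|\partial_x^m\Phi(x;z)|\prod_l(1+|z_l|)^B\ \Big|\ m\le3B,\ x>0,\ \eta\le\Re z_l\le6\Big\}.
\]
Let $\widetilde\Phi(w;z)\coloneqq\int_0^\infty\Phi(x;z)x^{w-1}\d x$.
We write $\int_{(\eta)}\d^*z$ for integration over the lines $\Re z_l=\eta$ with respect to $\prod_l(\d z_l/2\pi i)$.
For $X\ge1$ and $N>0$, set
\[
I(\bd)\coloneqq\int_{(\eta)}\Phi(|\bd|/X;z)\prod_{l=1}^rL(\tfrac12+z_l,\bd)N^{z_l}\,\d^*z.
\]
This is independent of $\eta\in(0,6)$.

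\begin{thm}\label{thm:twisted}
Let $X$ be large, $1\le N\le X$ and $\eta=1/\log X$. For every ideal $\fl$, we have
\begin{multline*}
\frac1X\sum_{d\in\cF_\sigma}\chi_d(\fl)I(d)=\frac{\kappa_S}{\zeta_F^S(2)}\int_{(\eta)}\widetilde\Phi(1;z)N^{z_1+\dots+z_r}\cH(z)\,\E_z[\X(\fl)]\,\d^*z\\
+O\Big(\|\Phi\|_\eta\,|\fl|\,(\log X)^C\,(N^r/X^2)^{\frac1{10}}\Big).
\end{multline*}
\end{thm}

These theorems are proved in \S\ref{sec:proofms} and \S\ref{sec:prooftw}.

\subsection{Two lemmas}

\begin{lem}\label{lem:window}
Let $r\in\{1,2\}$, $Y\ge1$ and $u\in\R$.
For each $d\in G$ with $|d|\sim Y$, let $\varphi_d$ be a smooth function on $\R^r$.
Suppose that its partial derivatives of order at most two in each variable are bounded by $\prod_l(1+|t_l|)^{-A-2}$.
Then
\[
\sum_{|d|\sim Y}\Big|\int_{\R^r}\varphi_d(t)\prod_lL(\tfrac12+it_l,d)e^{iut_l}\,\d t\Big|^{2/r}\ll Y M(Y).
\]
\end{lem}
\begin{proof}
Put $\widehat\varphi_d(y,\tau)\coloneqq\int_{\R^r}\varphi_d(t)e^{-iy\cdot t-|t-\tau|^2}\d t$.
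Integration by parts gives, uniformly in $d$,
\[
\widehat\varphi_d(y,\tau)\ll\prod_l(1+|y_l|)^{-2}(1+|\tau_l|)^{-A-2}.
\]
Insert $1=(2/\pi)^{r/2}\int e^{-2|t-\tau|^2}\d\tau$ in the integral of the lemma, and apply Fourier inversion to $\varphi_d(t)e^{-|t-\tau|^2}$.
The integral becomes a constant multiple of
\[
\int_{\R^r}\int_{\R^r}\widehat\varphi_d(y,\tau)\prod_l\Theta_d(u+y_l,\tau_l)\,\d y\,\d\tau.
\]
The assertion follows from the definition of $M(Y)$, by Minkowski's inequality if $r=1$ and by the Cauchy--Schwarz inequality if $r=2$.
\end{proof}

For $K\ge1$, set
\[
M^*(K)\coloneqq\sup_{Y\ge1}M(Y)(1+Y/K)^{-2}.
\]
This is finite by \eqref{eq:convex}.
For ideals $\fa$ and $\fl$, define
\begin{gather*}
T_\fa\coloneqq\sum_{\bd=(d,\fb)\in\widetilde\cF_\sigma,\ \fa\mid\fb}\chi_\bd(\fl)I(\bd),\\
T_\fa^0\coloneqq\frac{\kappa_SX}{|\fa|^2}\int_{(\eta)}\widetilde\Phi(1;z)\sum_{\fn_1,\dots,\fn_r}\prod_{\fp\mid\fm}(1-q^{-1})\prod_l\frac{\lambda(\fn_l)N^{z_l}}{|\fn_l|^{\frac12+z_l}}\,\d^*z.
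\end{gather*}
In the last sum, $\fm=\fl\fn_1\cdots\fn_r$ is required to be a square prime to $\fa$.

\begin{lem}\label{lem:poisson}
Put $K_0\coloneqq|\fa^2\fl|N^r/X$. For any $K\ge\max(1,K_0)$, we have
\[
T_\fa=T_\fa^0+O\big(\|\Phi\|_{1/8}\,|\fa\fl|\,N^{r/2}M^*(K)\big).
\]
\end{lem}
\begin{proof}
Both $T_\fa$ and $T_\fa^0$ vanish unless $\fa$ is prime to $\fl$, so assume this.
Take $\Re z_l=5$, expand the $L$-functions, and write $\fb=\fa\fb'$.
Mellin inversion gives
\[
T_\fa=\sum_{\fn_l\text{ prime to }\fa}\int_{(5)}\int_{(2)}\widetilde\Phi(w;z)\Big(\frac X{|\fa|^2}\Big)^w\cD(w,\fl\fn_1\cdots\fn_r)\prod_l\frac{\lambda(\fn_l)N^{z_l}}{|\fn_l|^{\frac12+z_l}}\,\d^*w\,\d^*z.
\]
Move $w$ to $\Re w=-3$.
By Lemma \ref{lem:dual}, the residues add up to $T_\fa^0$.
Insert \eqref{eq:dual}; all sums and integrals then converge absolutely.
In terms of $z_l'\coloneqq z_l+w-\frac12$, we obtain
\begin{equation}\label{eq:remainder}
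T_\fa-T_\fa^0=\sum_{d\in G}\frac{(|\fl|N^r)^{\frac12}}{|d|}\int_{(-3)}\int_{(\frac32)}\Big(\frac{|d|}{K_0}\Big)^w\Gamma_{d_S}(w)\widetilde\Phi(w;z)N^{\sum z_l'}R_d(z',w)\,\d^*z'\,\d^*w,
\end{equation}
where
\[
R_d(z',w)\coloneqq\prod_{\fp\nmid\fa}\ \sum_{m\ge0}c_m(\fp,z')\,g_d(\fp^{m+\operatorname{ord}_\fp\fl},w).
\]

Suppose $\Re z_l'>-\frac1{64}$ and $\Re w\le\frac14$.
By \eqref{eq:g} and \eqref{eq:cm}, the factor at $\fp\nmid\fa\fl$ is
\[
1+\chi_d(\fp)c_1+(\chi_d(\fp)^2-1)c_2+O(q^{-\frac98})
=\frac{L_\fp(z';\chi_d(\fp))}{1+c_2}\big(1+O(q^{-\frac98})\big).
\]
The factors at $\fp\mid\fl$ are $O(1)$.
Hence
\[
R_d(z',w)=H_d(z',w)\,\cZ_r(z')^{-1}\prod_lL(\tfrac12+z_l',d),
\]
where $H_d$ is holomorphic in this region and $H_d\ll C^{\omega(\fa\fl)}\ll|\fa\fl|^{1/2}$.
By Cauchy's estimate, its $z'$-derivatives satisfy the same bound on $\Re z_l'=0$.

In each term of \eqref{eq:remainder}, move the $z_l'$ to the imaginary axis.
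Divide the sum into ranges $|d|\sim Y$ with $Y=1,2,4,\dots$.
If $Y\le K_0$, also move $w$ to $\Re w=\frac14$, keeping $z'$ fixed.
No pole is crossed, and $\Re z_l$ stays in $[\frac14,5]$.
Integration by parts in $x$ gives
\[
\widetilde\Phi(w;z)\ll\frac{\|\Phi\|_{1/8}}{(1+|w|)^{3B}\prod_l(1+|z_l|)^{B}}
\ll\frac{\|\Phi\|_{1/8}}{(1+|w|)^{B}\prod_l(1+|z_l'|)^{B}},
\]
and the same holds for its $z$-derivatives.
We choose $C_0$ so large that this absorbs the polynomial growth of $\Gamma_{d_S}$, of $\cZ_r^{-1}$, and of the derivatives of $\cZ_r^{-1}$ of order at most two in each variable.
For fixed $w$ we apply Lemma \ref{lem:window} with $u=\log N$.
When $r=1$ we also use the Cauchy--Schwarz inequality, and when $r=0$ we simply count the $d$.
After integration over $w$, the range $|d|\sim Y$ contributes
\[
\ll\|\Phi\|_{1/8}\,|\fa\fl|\,N^{r/2}\,(Y/K_0)^{\Re w}M(Y).
\]
Since $M(Y)\le(1+Y/K_0)^2M^*(K)$, summing over $Y$ proves the lemma.
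\end{proof}

\subsection{Proof of Theorem \ref{thm:meansquare}}\label{sec:proofms}

Fix for the rest of the paper a smooth function $W\ge0$, supported in $[\frac12,16]$, with $W\ge1$ on $[1,8]$.
Let $Y\ge1$ and $t\in\R$.
Put $T\coloneqq2+|t|$ and $\Delta\coloneqq4M^*(Y)$, so that $1\le M(Y)\le\Delta$.
Let $\varphi$ be holomorphic on $-\frac18\le\Re z\le6$, with $|\varphi(z)|\le e^{-|\Im z-t|}$, and set
\[
J_\bd(N)\coloneqq\int_{(0)}L(\tfrac12+z,\bd)N^z\varphi(z)\,\d^*z.
\]
We first show that, for each $\sigma$,
\begin{equation}\label{eq:claim}
\frac1Y\sum_{d\in\cF_\sigma,\ |d|\sim Y}|J_d(N)|^2\ll T^C(\Delta T^{2A})^{\frac45}\qquad(0<N\le4Y).
\end{equation}

Let $P\ge P_0$, where $P_0\geq4$ is a large constant.
There are at least $P^{1/2}$ primes with $P\le q<2P$.
For each of them, removing the Euler factor at $\fp$ gives
\[
J_d(N)=J_{(d,\fp)}(N)+\frac{\lambda(\fp)\chi_d(\fp)}{q^{1/2}}J_d(N/q)-\frac{\chi_d(\fp)^2}qJ_d(N/q^2).
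\]
By Lemma \ref{lem:window}, the squares of the absolute values of the last two terms sum over $d$ to $\ll P^{-3/4}Y\Delta T^{2A+4}$.
For the first term, put $X\coloneqq YP^2$.
Then
\begin{equation}\label{eq:inflate}
\sum_{P\le q<2P}\ \sum_{d\in\cF_\sigma,\ |d|\sim Y}|J_{(d,\fp)}(N)|^2\le\sum_{\bd\in\widetilde\cF_\sigma}W(|\bd|/X)\,|J_\bd(N)|^2.
\end{equation}
The right side is the sum $T_\fa$ for $r=2$, $\fa=\fl=\fo_S$ and $\Phi=W(x)\varphi(z_1)\overline{\varphi(\bar z_2)}$.
We have $\|\Phi\|_{1/8}\ll T^{2B}$ and $N^2/X\le Y$.
Thus the error in Lemma \ref{lem:poisson}, with $K=Y$, is $\ll Y\Delta T^{2A+C}$.

The main term is $\ll XT^C$.
Indeed, as in \S\ref{sec:euler}, the Dirichlet series in $T_\fa^0$ is $\cZ_2(z)$ times a bounded holomorphic function on $\Re z_l>-\frac1{64}$.
If $N\le1$, we estimate the integral on $\Re z_l=1$.
If $N>1$, we take $\Re z_2=\frac1{200}$ and move $z_1$ to $\Re z_1=-\frac1{100}$.
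On the new lines, and in the residue at $z_1=-z_2$, we have $|N^{z_1+z_2}|\le1$.
This gives the bound in both cases.

Averaging over $\fp$, we find that the left side of \eqref{eq:claim} is
\[
\ll T^C\big(P^2+P^{-\frac12}\Delta T^{2A}\big).
\]
The choice $P=P_0(\Delta T^{2A})^{2/5}$ proves \eqref{eq:claim}.

Next we show that \eqref{eq:claim} holds with $\Theta_d(u,t)$ in place of $J_d(N)$, for every $u$.
If $e^u\le Y$, take $N=e^u$ and let $\varphi$ be a constant multiple of $e^{(z-it)^2}$.
If $e^u>Y$, then \eqref{eq:FE} gives
\[
\Theta_d(u,t)=2\pi\ve_\sigma\int_{(0)}L(\tfrac12+z,d)\,N_d^z\,\frac{\gamma(z)}{\gamma(-z)}e^{(z+it)^2}\d^*z,\qquad N_d\coloneqq|d|^2e^{-u}.
\]
Here $N_0\le N_d\le4N_0$, with $N_0\coloneqq Y^2e^{-u}<Y$.
Thus $|\Theta_d(u,t)|\ll T^C|J_d(N_d)|$ for a function $\varphi$, independent of $d\in\cF_\sigma$, such that both $\varphi(z)$ and $z\varphi(z)$ satisfy our hypothesis with $-t$ in place of $t$.
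We remove the dependence of $N_d$ on $d$ by the inequality
\[
|J_d(N_d)|^2\ll\int_{N_0}^{4N_0}\big(|J_d(N)|^2+|NJ_d'(N)|^2\big)\frac{\d N}N,
\]
and apply \eqref{eq:claim} to $\varphi(z)$ and $z\varphi(z)$.

The resulting exponent $C$ is independent of $A$, so we may fix $A\ge5C/2$.
Then $T^{C+8A/5}\le T^{2A}$, and we have proved $M(Y)\ll M^*(Y)^{4/5}$.
For $K\ge1$, the inequality $1+Y'/K\le(1+Y'/Y)(1+Y/K)$ shows that $M^*(Y)\le(1+Y/K)^2M^*(K)$.
Hence
\[
M(Y)(1+Y/K)^{-2}\ll M^*(K)^{\frac45}.
\]
Taking the supremum over $Y$ gives $M^*(K)\ll M^*(K)^{4/5}$, uniformly in $K$.
As $M^*(K)$ is finite, we conclude that $M(K)\le4M^*(K)\ll1$. \qed

\subsection{Proof of Theorem \ref{thm:twisted}}\label{sec:prooftw}

For a complex number $z$ with $\Re z=\eta$, Cauchy's formula gives
\[
L(\tfrac12+z,d)=\Big(\int_{(2)}-\int_{(0)}\Big)L(\tfrac12+s,d)\frac{e^{(s-z)^2}}{s-z}\,\d^*s.
\]
The first integral is $O(1)$.
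Applying Lemma \ref{lem:window} and Theorem \ref{thm:meansquare} to the second, we obtain
\begin{equation}\label{eq:crude}
\sum_{|d|\le Y}|L(\tfrac12+z,d)|^2\ll Y\eta^{-6}(1+|z|)^{2A+4}.
\end{equation}

By M\"obius inversion, $\sum_{d\in\cF_\sigma}\chi_d(\fl)I(d)=\sum_\fa\mu(\fa)T_\fa$.
Put $R\coloneqq(X^2/N^r)^{1/5}$.
Lemma \ref{lem:poisson} and Theorem \ref{thm:meansquare} give
\[
\sum_{|\fa|\le R}|T_\fa-T_\fa^0|\ll\|\Phi\|_\eta\,|\fl|\,R^2N^{r/2}.
\]
On $\Re z=\eta$ we have $|N^z|\le e$ and $|L(\frac12+z,(d,\fb))|\le2^{\omega(\fb)}|L(\frac12+z,d)|$.
Hence \eqref{eq:crude} yields
\[
\sum_{|\fa|>R}|\mu(\fa)T_\fa|\ll\|\Phi\|_\eta\,\eta^{-6}\sum_{|\fb|>R}8^{\omega(\fb)}\frac X{|\fb|^2}\ll\|\Phi\|_\eta\,\eta^{-6}XR^{-\frac12}.
\]
By \eqref{eq:abs}, we also have $\sum_{|\fa|>R}|T_\fa^0|\ll\|\Phi\|_\eta\,\eta^{-C}X/R$.
These errors are acceptable, since $R^2N^{r/2}=XR^{-1/2}=X(N^r/X^2)^{1/10}$.
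Finally, for a square $\fm$,
\[
\prod_{\fp\mid\fm}(1-q^{-1})\sum_{\fa\text{ prime to }\fm}\frac{\mu(\fa)}{|\fa|^2}=\frac{\E[\X(\fm)]}{\zeta_F^S(2)}.
\]
Thus $X^{-1}\sum_\fa\mu(\fa)T_\fa^0$ is the asserted main term, by \eqref{eq:model}. \qed

\section{Mollified moments}\label{sec:mollified}

From now on we fix $\sigma$ with $\ve_\sigma=1$ and let $X$ be large.
For a function $f$ on $\cF_\sigma$, put
\[
\langle f\rangle\coloneqq\frac1X\sum_{d\in\cF_\sigma}W(|d|/X)f(d).
\]
We write $L$ for the function $d\mapsto L(\frac12,d)$, and set
\[
\eta\coloneqq1/\log X,\qquad J\coloneqq\lfloor\log\log X\rfloor,\qquad j_0\coloneqq\lceil2\log J\rceil.
\]

\subsection{Decomposition of the central value}

From \eqref{eq:FE} we obtain the approximate functional equation
\begin{equation}\label{eq:AFE}
L(\tfrac12,d)=\sum_\fn\frac{\lambda(\fn)\chi_d(\fn)}{|\fn|^{1/2}}V\Big(\frac{|\fn|}{|d|}\Big),\qquad
V(y)\coloneqq\int_{(1)}\frac{2\gamma(z)}{z\gamma(0)}y^{-z}\,\d^*z.
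\end{equation}
We have $V(y)=2+O(y^{1/4})$ and $V(y)\ll y^{-10}$, and these estimates may be differentiated with respect to $\log y$.

Fix a smooth real function $\Psi$ which is $0$ on $(-\infty,1]$ and $2$ on $[2,\infty)$.
Put $\psi(x)\coloneqq\Psi(x)-\Psi(x/e)$, which is supported in $[1,2e]$.
For $j_0\le j\le J$, define
\[
B_j(d)\coloneqq\sum_\fn\frac{\lambda(\fn)\chi_d(\fn)}{|\fn|^{1/2}}\,\psi\Big(\frac{\log(X/|\fn|)}{e^j}\Big),
\]
and define $B_*$ by
\begin{equation}\label{eq:decomp}
L=B_*+\sum_{j=j_0}^JB_j.
\end{equation}

\begin{lem}\label{lem:last}
We have $\langle B_*^2\rangle\ll J^{12}$.
\end{lem}
\begin{proof}
Put $h_0\coloneqq e^{j_0}\asymp J^2$.
The sum over $j$ telescopes, and $\log X<e^{J+1}$.
Hence $B_*(d)$ is the sum in \eqref{eq:AFE} with the weight $\rho_d(\log(X/|\fn|))$, where
\[
\rho_d(x)\coloneqq V(Xe^{-x}/|d|)-\Psi(x/h_0).
\]
For $|d|\asymp X$, this function and each of its derivatives are $O(e^{10x})$ for $x<0$, $O(1)$ on $[0,2h_0]$, and $O(e^{-x/4})$ for $x>2h_0$.
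With $\widehat\rho_d(z)\coloneqq\int_\R\rho_d(x)e^{-xz}\d x$, we therefore have
\[
B_*(d)=\int_{(0)}L(\tfrac12+z,d)X^z\widehat\rho_d(z)\,\d^*z.
\]
Integration by parts shows that $\widehat\rho_d(it)$ and its first two derivatives are $\ll h_0^3(1+|t|)^{-A-2}$.
Lemma \ref{lem:window} and Theorem \ref{thm:meansquare} give $\langle B_*^2\rangle\ll h_0^6$.
\end{proof}

\subsection{Comparison with the random model}

Fix $j$ with $j_0\le j\le J$, and put $h\coloneqq e^j$ and $N\coloneqq Xe^{-h}$.
Then $J^2\le h\le\log X$, and
\[
B_j(d)=\int_{(\eta)}L(\tfrac12+z,d)N^z\phi(z)\,\d^*z,\qquad
\phi(z)\coloneqq h\int_1^{2e}\psi(x)e^{-(x-1)hz}\d x.
\]
For each fixed $b>0$ we have
\begin{equation}\label{eq:phi}
\phi(z)\ll_b h(1+h|z|)^{-b}\qquad(\Re z\ge0).
\end{equation}

Let $Q=\sum_\fl c(\fl)\chi(\fl)$ be a polynomial in variables $\chi(\fp)$, where $\chi(\fl)$ denotes the monomial attached to $\fl$.
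We evaluate it at $\chi=\chi_d$ inside $\langle\ \rangle$ and at $\chi=\X$ inside expectations.
The norm $\|Q\|\coloneqq\sum_\fl|c(\fl)||\fl|$ is submultiplicative.
We write $\E_0$ for $\E_z$ with $r=1$ and $z=0$; it is the expectation for a probability measure.

\begin{lem}\label{lem:compare}
There are constants $\kappa_0,\kappa_1>0$ such that, if $\|Q\|\le e^{h/100}$, then
\begin{align*}
\langle Q\rangle&=\kappa_0\,\E[Q]+O(e^{-h/300}),\\
\langle LQ\rangle&=\kappa_1\,\E_0[Q]+O(e^{-h/300}),\\
\langle B_j^2Q\rangle&=\kappa_0\int_{(\eta)}\phi(z_1)\phi(z_2)N^{z_1+z_2}\cH(z)\,\E_z[Q]\,\d^*z+O(e^{-h/300}).
\end{align*}
\end{lem}
\begin{proof}
Put $\kappa_0\coloneqq\kappa_S\widetilde W(1)/\zeta_F^S(2)$.
The first formula is Theorem \ref{thm:twisted} with $r=0$ and $\Phi=W$.
The third is the case $r=2$, $\Phi=W(x)\phi(z_1)\phi(z_2)$.
Its error is $\ll h^2(\log X)^Ce^{-h/5}\|Q\|$, which is acceptable because $h\ge J^2$.

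For the second, apply the theorem with $r=1$, with $X$ in place of $N$, and with $\Phi=2W(x)x^z\gamma(z)/(z\gamma(0))$.
By \eqref{eq:AFE}, we have $I(d)=W(|d|/X)L(\frac12,d)$, and $\|\Phi\|_\eta\ll\log X$.
In the main term, move the contour to $\Re z=-\frac1{70}$.
The only pole is at $z=0$.
It contributes $\kappa_1\E_0[Q]$, where $\kappa_1\coloneqq2\kappa_0\cH(0)$ is positive because $L^S(1,\pi,\Ad)>0$.
The total error is $\ll X^{-1/70}\|Q\|\le e^{-h/300}$.
\end{proof}

\subsection{Mollifiers}

Define
\[
P_i\coloneqq\sum_{\fp\text{ in the $i$-th block}}\frac{\lambda(\fp)\chi(\fp)}{q^{1/2}},\qquad
U_n\coloneqq\sum_{i=1}^nP_i,\qquad \Pi_n\coloneqq\exp(U_n-n/2).
\]
The quantity $\Pi_n$ serves as a substitute for the Euler product over the first $n$ blocks.
Let $m_0$ be a large fixed integer.
For $j_0\le j\le J$ and $0\le n\le j-m_0$, set
\[
\cG_{j,n}\coloneqq\{d\in\cF_\sigma\mid |P_i(d)|\le j-i\ \text{ for }1\le i\le n\}.
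\]
Put $\cG_{j,n}'\coloneqq\cG_{j,n}\setminus\cG_{j,n+1}$ for $n<j-m_0$, and $\cG_{j,n}'\coloneqq\cG_{j,n}$ for $n=j-m_0$.
For each $j$, the sets $\cG_{j,n}'$ partition $\cF_\sigma$.
Finally, put
\[
(\nu_0,\nu_1,\nu_2)\coloneqq(1,L,B_j^2),\qquad(\Lambda_0,\Lambda_1,\Lambda_2)\coloneqq(1,1,e^j(J-j+1)).
\]

\begin{prop}\label{prop:moll}
Suppose that $m_0$ is sufficiently large.
\begin{itemize}
\item[(1)] Let $r\in\{0,1,2\}$, $j_0\le j\le J$, $0\le n\le j-m_0$ and $a_1,\dots,a_n\in[-2,2]$. Uniformly in these parameters,
\[
\Big\langle\nu_r\exp\Big(\sum_{i\le n}a_iP_i\Big)\1_{\cG_{j,n}}\Big\rangle\ll\Lambda_r\exp\Big(\sum_{i\le n}\big(ra_i+\tfrac12a_i^2\big)v_i\Big).
\]
If $\cG_{j,n}$ is replaced by $\cG_{j,n}'$, the right side may be multiplied by $e^{-10(j-n)}$.
\item[(2)] For $n=J-m_0$ and $|a|\le2$, we have
\[
\langle L\,e^{aU_n}\1_{\cG_{J,n}}\rangle\gg e^{(a+a^2/2)J}.
\]
\end{itemize}
\end{prop}
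\begin{proof}
We begin with estimates in the model, in which the implied constants are independent of $m_0$.
Let $\Re z_l\ge0$, $|a|\le2$ and $b\coloneqq a\lambda(\fp)q^{-1/2}$.
From \eqref{eq:cm} we obtain
\[
\E[L_\fp(z;\X(\fp))e^{b\X(\fp)}]=1+c_2+bc_1+\tfrac12b^2+O(q^{-\frac98}).
\]
Dividing by the case $b=0$ and multiplying over the $i$-th block, we find
\begin{equation}\label{eq:mgf}
\E_z[e^{aP_i}]=\exp\Big(\sum_\fp\Big\{\frac{\lambda(\fp)^2}q\Big(a\sum_lq^{-z_l}+\frac{a^2}2\Big)+O(q^{-\frac98})\Big\}\Big).
\end{equation}
Its absolute value is $\asymp1$, by Lemma \ref{lem:mertens}.
Also $\E|\varrho_\fp|^2=1+O(\lambda(\fp)^2/q+q^{-3/2})$.
Hence the Cauchy--Schwarz inequality gives, for any function $f$,
\begin{equation}\label{eq:CS}
|\E_z[f(P_i)]|\ll\E[|f(P_i)|^2]^{\frac12}.
\end{equation}
Since $\E[e^{yP_i}]\le e^{y^2v_i/2}$ for real $y$, we have $\E[P_i^{4m}]\le(Cm)^{2m}$ for integers $m\ge1$.
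Therefore
\begin{equation}\label{eq:bad}
|\E_z[(P_i/m)^{2m}]|\ll(C/m)^m\ll e^{-10m}.
\end{equation}

Let $f_m(x)\coloneqq\sum_{l=0}^{20m}x^l/l!$.
As a Taylor polynomial of $e^x$ of even degree, it is positive on $\R$.
It satisfies $|e^x-f_m(x)|\le e^{-20m+3|x|}$.
Together with \eqref{eq:CS}, this gives
\begin{gather}
f_m(x)=e^x(1+O(e^{-12m}))\qquad(|x|\le2m),\label{eq:trunc1}\\
\E_z[f_m(aP_i)]=\E_z[e^{aP_i}]\,(1+O(e^{-20m})).\label{eq:trunc2}
\end{gather}

Now let $Q\coloneqq\prod_{i\le n}f_{j-i}(a_iP_i)$.
This is positive everywhere, and $Q\asymp\exp(\sum a_iP_i)$ on $\cG_{j,n}$ by \eqref{eq:trunc1}.
We shall also use
\[
Q'\coloneqq Q\cdot\Big(\frac{P_{n+1}}{j-n-1}\Big)^{2(j-n-1)},\qquad
Q''\coloneqq Q\cdot\Big(1-\sum_{i\le n}\frac{P_i^2}{(j-i)^2}\Big),
\]
the former only when $n<j-m_0$.
Since $\log(2+\|P_i\|)\ll e^i$, the logarithm of the norm of each of these three polynomials is
\[
\ll\sum_{i\le j-m_0}(j-i)e^i\ll m_0e^{-m_0}h.
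\]
Thus Lemma \ref{lem:compare} applies to them when $m_0$ is large.
Its error terms are negligible, because all the right sides in the proposition are $\gg h^{-C}$.

(1) As $\nu_r\ge0$, it suffices to bound $\langle\nu_rQ\rangle$.
Put $\Omega\coloneqq\exp(\sum_{i\le n}(ra_i+a_i^2/2)v_i)$.
We have
\[
\sum_{\log q\le e^n}\frac{\lambda(\fp)^2}q|q^{-z_l}-1|\ll\sum_{i\le n}\min(1,e^i|z_l|)\ll\log(2+h|z_l|).
\]
Hence \eqref{eq:mgf} and \eqref{eq:trunc2} give
\[
|\E_z[Q]|\ll\Omega\prod_l(1+h|z_l|)^C.
\]
This settles the cases $r=0,1$.
For $r=2$, we use \eqref{eq:phi} and the bound $\cH(z)\ll|z_1+z_2|^{-1}\prod_l(1+|z_l|)^C$ on $\Re z_l=\eta$.
They give
\[
\langle B_j^2Q\rangle\ll\Omega\int_{\R^2}\frac{h^2\,\d t_1\,\d t_2}{(\eta+|t_1+t_2|)(1+h|t_1|)^2(1+h|t_2|)^2}
\ll\Omega\,h\log\Big(2+\frac1{h\eta}\Big)\ll\Omega\Lambda_2.
\]
If $n<j-m_0$, then $Q'\ge0$ everywhere and $Q'\ge Q$ on $\cG_{j,n}'$.
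The same argument applied to $Q'$ gains the factor $e^{-10(j-n)}$, by \eqref{eq:bad}.
If $n=j-m_0$, this factor is a constant.

(2) Take $j=J$ and $a_i=a$.
We have $Q''\le0$ outside $\cG_{J,n}$, and $Q''\le Q\ll e^{aU_n}$ on it.
Since $L\ge0$, it suffices to bound $\langle LQ''\rangle$ from below.
By \eqref{eq:CS} and $f_m(x)\le e^{|x|}$, we have $\E_0[P_i^2f_m(aP_i)]\ll1$.
Also $\E_0[f_m(aP_i)]\gg1$ for $m\ge m_0$.
Hence
\[
\E_0[Q'']=\E_0[Q]\Big(1+O\Big(\sum_{m\ge m_0}m^{-2}\Big)\Big)\ge\tfrac12\E_0[Q].
\]
This is $\gg e^{(a+a^2/2)n}$ by \eqref{eq:mgf}, \eqref{eq:trunc2} and Lemma \ref{lem:mertens}.
\end{proof}

\section{Proof of Theorem \ref{thm:moments}}\label{sec:proof}

Fix $0<k\le2$ and write $\beta=\beta(k)$.
By positivity and dyadic summation, it suffices to prove that $\langle L^k\rangle\ll e^{\beta J}$, and that $\langle L^k\rangle\gg e^{\beta J}$ when $k>2-\sqrt2$.

For $a=k-r$ we have $ra+a^2/2-a/2=\beta-\beta(r)$.
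Hence Proposition \ref{prop:moll} (1) and Lemma \ref{lem:mertens} give
\begin{gather}
\langle\Pi_n^k\1_{\cG_{j,n}}\rangle+\langle L\,\Pi_n^{k-1}\1_{\cG_{j,n}}\rangle\ll e^{\beta n},\label{eq:m01}\\
\langle B_j^2\,\Pi_n^{k-2}\1_{\cG_{j,n}}\rangle\ll(J-j+1)\,e^{j-n}e^{\beta n}.\label{eq:m2}
\end{gather}
With $\cG_{j,n}'$ in place of $\cG_{j,n}$, both bounds gain the factor $e^{-10(j-n)}$.
Proposition \ref{prop:moll} (2) gives
\begin{equation}\label{eq:mlow}
\langle L\,\Pi_n^{k-1}\1_{\cG_{J,n}}\rangle\gg e^{\beta J}\qquad(n=J-m_0).
\end{equation}

\subsection{Upper bounds}

For $y\ge0$ and $k\le r$ we have $y^k\le\Pi_n^k+y^r\Pi_n^{k-r}$.
We apply this on $\cG_{j,n}'$ and sum over $n$.
If $k\le1$, we take $y=L$, $r=1$ and $j=J$, and obtain
\[
\langle L^k\rangle\ll\sum_{n\le J}e^{\beta n-10(J-n)}\ll e^{\beta J}.
\]
If $1<k\le2$, we take $y=|B_j|$ and $r=2$, and obtain $\langle|B_j|^k\rangle\ll(J-j+1)e^{\beta j}$ in the same way.
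Now $\beta>0$.
Thus \eqref{eq:decomp}, Lemma \ref{lem:last} and Minkowski's inequality give
\[
\langle L^k\rangle^{1/k}\ll J^6+\sum_{j\le J}(J-j+1)e^{\beta j/k}\ll e^{\beta J/k}.
\]

\subsection{Lower bounds}

From now on $n\coloneqq J-m_0$ and $\cG\coloneqq\cG_{J,n}$.
If $1\le k\le2$, H\"older's inequality gives
\[
\langle L\,\Pi_n^{k-1}\1_\cG\rangle\le\langle L^k\rangle^{1/k}\langle\Pi_n^k\1_\cG\rangle^{1-1/k},
\]
and the lower bound follows from \eqref{eq:m01} and \eqref{eq:mlow}.

Suppose now that $2-\sqrt2<k<1$.
Then
\[
\delta\coloneqq\tfrac17\big(2k-1-\tfrac12k^2\big)
\]
satisfies $0<\delta<\frac14$.
This is the only place where the lower limit for $k$ is used.
For $H\ge1$, set
\[
\cB\coloneqq\{d\in\cG\mid|U_n-U_i-k(n-i)|\le H+\delta(n-i)\ \text{ for }0\le i\le n\}.
\]

\begin{lem}\label{lem:first}
If $H$ is a sufficiently large constant, then $\langle L\,\Pi_n^{k-1}\1_\cB\rangle\gg e^{\beta J}$.
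\end{lem}
\begin{proof}
We have
\[
\1_{\cG\setminus\cB}\le\1_\cG\sum_{i=0}^n\sum_\pm\exp\big(\pm\delta(U_n-U_i-k(n-i))-\delta H-\delta^2(n-i)\big).
\]
Multiply by $L\,\Pi_n^{k-1}$.
To each term apply Proposition \ref{prop:moll} (1) with $r=1$ and $j=J$, taking $a_l=k-1$ for $l\le i$ and $a_l=k-1\pm\delta$ for $l>i$.
Changing $a$ from $k-1$ to $k-1\pm\delta$ adds $\pm k\delta+\delta^2/2$ to $a+a^2/2$.
By Lemma \ref{lem:mertens}, we obtain
\[
\langle L\,\Pi_n^{k-1}\1_{\cG\setminus\cB}\rangle\ll e^{\beta J-\delta H}\sum_{i=0}^ne^{-\delta^2(n-i)/2}\ll e^{\beta J-\delta H},
\]
with implied constants independent of $H$.
The assertion follows from \eqref{eq:mlow}.
\end{proof}

We fix such an $H$.
On the set $\cB$, the second moment of $L$ can be bounded with the longest mollifier.

\begin{lem}\label{lem:second}
We have $\langle L^2\,\Pi_n^{k-2}\1_\cB\rangle\ll e^{\beta J}$.
\end{lem}
\begin{proof}
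On $\cB$ we have $\Pi_n\gg\Pi_i\,e^{(k-\frac12-\delta)(n-i)}$ for $0\le i\le n$.
Since $(2-k)(k-\frac12)=7\delta-\beta$, it follows that
\begin{equation}\label{eq:growth}
\Pi_n^{k-2}\ll\Pi_i^{k-2}\,e^{(\beta-5\delta)(n-i)}\qquad\text{on }\cB.
\end{equation}
The case $i=0$ and Lemma \ref{lem:last} give
\begin{equation}\label{eq:Bstar}
\langle B_*^2\,\Pi_n^{k-2}\1_\cB\rangle\ll J^{12}e^{(\beta-5\delta)J}\ll e^{\beta J}.
\end{equation}

For $j_0\le j\le J$, put
\[
n_j\coloneqq\max\big(0,\ \lfloor j-m_0-4H-4-4\delta(J-j)\rfloor\big).
\]
Then $n_j\le j-m_0$, $n-n_j\ge J-j$, and $j-n_j\le4\delta(J-j)+O(1)$.
Let $d\in\cB$ and $1\le i\le n_j$.
The conditions defining $\cB$ at $i-1$ and at $i$ imply
\[
|P_i(d)|\le2H+2+2\delta(J-j)+2\delta(j-i)\le j-i.
\]
Hence $\cB\subset\cG_{j,n_j}$.
We apply \eqref{eq:growth} with $i=n_j$, and then \eqref{eq:m2}, to get
\begin{equation}\label{eq:Bj}
\begin{split}
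\langle B_j^2\,\Pi_n^{k-2}\1_\cB\rangle&\ll(J-j+1)\,e^{j-n_j}\,e^{\beta n-5\delta(n-n_j)}\\
&\ll(J-j+1)\,e^{-\delta(J-j)}e^{\beta J}.
\end{split}
\end{equation}
The lemma follows from \eqref{eq:decomp}, \eqref{eq:Bstar}, \eqref{eq:Bj} and Minkowski's inequality.
\end{proof}

Finally, put $\theta\coloneqq1/(2-k)\in(0,1)$.
We have $L\,\Pi_n^{k-1}=(L^k)^\theta(L^2\Pi_n^{k-2})^{1-\theta}$.
By H\"older's inequality and Lemmas \ref{lem:first} and \ref{lem:second},
\[
e^{\beta J}\ll\langle L\,\Pi_n^{k-1}\1_\cB\rangle\le\langle L^k\rangle^\theta\langle L^2\,\Pi_n^{k-2}\1_\cB\rangle^{1-\theta}\ll\langle L^k\rangle^\theta e^{(1-\theta)\beta J}.
\]
Thus $\langle L^k\rangle\gg e^{\beta J}$, and Theorem \ref{thm:moments} is proved. \qed

\begin{thebibliography}{SW2}

\bibitem[AB]{AB} L.-P. Arguin and E. Bailey, \emph{Large deviation estimates of Selberg's central limit theorem and applications}, Int. Math. Res. Not. (2023), no.~23, 20574--20612.

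\bibitem[BB]{BB} V. Blomer and F. Brumley, \emph{On the Ramanujan conjecture over number fields}, Ann. of Math. \textbf{174} (2011), 581--605.

\bibitem[Br]{Br} F. Brumley, \emph{Effective multiplicity one on $\GL_N$ and narrow zero-free regions for Rankin--Selberg $L$-functions}, Amer. J. Math. \textbf{128} (2006), 1455--1474.

\bibitem[FF]{FF} B. Fisher and S. Friedberg, \emph{Double Dirichlet series over function fields}, Compos. Math. \textbf{140} (2004), 613--630.

\bibitem[FH]{FH} S. Friedberg and J. Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\GL(2)$}, Ann. of Math. \textbf{142} (1995), 385--423.

\bibitem[GZ]{GZ} P. Gao and L. Zhao, \emph{Lower bounds for moments of quadratic twists of modular $L$-functions}, arXiv:2110.02365.

\bibitem[GJ]{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{11} (1978), 471--542.

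\bibitem[Gu]{Guo} J. Guo, \emph{On the positivity of the central critical values of automorphic $L$-functions for $\GL(2)$}, Duke Math. J. \textbf{83} (1996), 157--190.

\bibitem[Ha]{Ha} A. J. Harper, \emph{Sharp conditional bounds for moments of the Riemann zeta function}, arXiv:1305.4618.

\bibitem[HS]{HS} W. Heap and K. Soundararajan, \emph{Lower bounds for moments of zeta and $L$-functions revisited}, Mathematika \textbf{68} (2022), 1--14.

\bibitem[KS]{KS} J. P. Keating and N. C. Snaith, \emph{Random matrix theory and $L$-functions at $s=1/2$}, Comm. Math. Phys. \textbf{214} (2000), 91--110.

\bibitem[KL]{KL} D. Kriz and C. Li, \emph{Goldfeld's conjecture and congruences between Heegner points}, Forum Math. Sigma \textbf{7} (2019), e15.

\bibitem[KN]{KN} D. Kriz and A. C. Nordentoft, \emph{Horizontal $p$-adic $L$-functions}, arXiv:2310.20678.

\bibitem[Li]{Li} X. Li, \emph{Moments of quadratic twists of modular $L$-functions}, Invent. Math. \textbf{237} (2024), 697--733.

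\bibitem[On]{On} K. Ono, \emph{Nonvanishing of quadratic twists of modular $L$-functions and applications to elliptic curves}, J. Reine Angew. Math. \textbf{533} (2001), 81--97.

\bibitem[OS]{OS} K. Ono and C. Skinner, \emph{Non-vanishing of quadratic twists of modular $L$-functions}, Invent. Math. \textbf{134} (1998), 651--660.

\bibitem[OA1]{OA1} OpenAI, \emph{Goldfeld's analytic density conjecture and the $2$-converse for elliptic curves}, preprint (2026), \texttt{github.com/openai/math}.

\bibitem[OA2]{OA2} OpenAI, \emph{The mean analytic rank of quadratic twists of elliptic curves}, preprint (2026), \texttt{github.com/openai/math}.

\bibitem[RS]{RS} M. Radziwi\l\l\ and K. Soundararajan, \emph{Moments and distribution of central $L$-values of quadratic twists of elliptic curves}, Invent. Math. \textbf{202} (2015), 1029--1068.

\bibitem[Sa]{Sa} H. Saito, \emph{On Tunnell's formula for characters of $\GL(2)$}, Compositio Math. \textbf{85} (1993), 99--108.

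\bibitem[Sm]{Sm} A. Smith, \emph{The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture}, arXiv:2503.17619.

\bibitem[SY]{SY} K. Soundararajan and M. P. Young, \emph{The second moment of quadratic twists of modular $L$-functions}, J. Eur. Math. Soc. \textbf{12} (2010), 1097--1116.

\bibitem[SW1]{SW1} M. Suzuki and S. Wakatsuki, \emph{Zeta functions and nonvanishing theorems for toric periods on $\GL_2$}, arXiv:2005.02017.

\bibitem[SW2]{SW2} M. Suzuki and S. Wakatsuki, \emph{Explicit mean value theorems for toric periods and automorphic $L$-functions}, arXiv:2103.04589.

\bibitem[Tu]{Tu} J. B. Tunnell, \emph{Local $\epsilon$-factors and characters of $\GL(2)$}, Amer. J. Math. \textbf{105} (1983), 1277--1307.

\bibitem[Wa]{Wa} J.-L. Waldspurger, \emph{Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie}, Compositio Math. \textbf{54} (1985), 173--242.

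\end{thebibliography}

\end{document}
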